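# Intrinsic volumes of manifolds with curvature bounded below: integrability up to the critical exponent.

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is shown that on a unit ball of a complete Riemannian manifold with sectional curvature at least $-1$, all powers $R^j$ of the curvature tensor are bounded in $L^p$ for every $p<1$, by a constant depending only on $p$ and the dimension. This includes the Gauss–Bonnet integrand and the densities of all intrinsic volumes. Collapse is allowed, and the statement is false for $p>1$. As a consequence, Alesker's conjectured bound on the intrinsic volumes holds in all dimensions and degrees up to an arbitrarily small power of the maximal curvature. The positivity of $R^j$, which fails for $j\ge3$, is replaced by an argument based on the Monge–Ampère equation.

## 0 Introduction.

### 0.1 An overview of the problem.

The intrinsic volumes $V_0,\dots,V_n$ of a Riemannian manifold are basic examples of valuations on manifolds. On a closed manifold $M^n$ they vanish when $n-k$ is odd. The others are given by Weyl's formula [W]

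$$V_{n-2j}(M)=\frac1{(2\pi)^j\,j!}\int_M\operatorname{tr}(R^j)\,d\mathrm{vol},$$

where $R^j$ is the $j$-th power of the curvature tensor in the algebra of double forms.

In [A1] Alesker introduced the push-forward of valuations, which is modelled on integration along the fibers with respect to the Euler characteristic. In [A2], in a joint project with Petrunin, he conjectured that such integration also describes the limits of $V_k$ along collapsing sequences with a lower curvature bound. The first conjecture of that program is the following.

**0.1.1 Conjecture** ([A2]). *If $M^n$ is closed, $\sec\ge-1$ and $\operatorname{diam}M\le D$, then $|V_k(M)|\le C(n,D)$ for all $k$.*

The cases recorded in [A2] are $k=n$ (Bishop), $k=0$ (Gromov [Gr]) and $k=n-2$ (Petrunin [Pet]). Lebedeva and Petrunin [LP] proved the convergence of $V_{n-2}$ in the absence of collapse. For recent work on the integral of the scalar curvature see [Li], [GLL].

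The estimates for the scalar curvature rest on positivity, and positivity is not available in higher degrees. If $\sec\ge0$ then $\operatorname{tr}R^2\ge0$ [Ch], but $\operatorname{tr}R^3$ may be negative [Ge]. Petrunin's theorem bounds $\int|R|$. So it controls $R^j$ only in $L^{1/j}$, and gives $|V_{n-2j}|\le CK^{j-1}$ when $-1\le\sec\le K$, $K\ge1$. The goal of this article is to raise the exponent $1/j$ to any $p<1$.

### 0.2 The main results and the method.

**0.2.1 Theorem.** *Let $M^n$ be a complete Riemannian manifold with $\sec\ge-1$, let $x\in M$ and $2j\le n$. Then for all $\alpha>0$ and $\Lambda\ge1$*

$$\int_{B(x,1)}\min(|R^j|,\Lambda)\,d\mathrm{vol}\le C(n,\alpha)\,\Lambda^\alpha .$$

*Equivalently, $\int_{B(x,1)}|R^j|^p\,d\mathrm{vol}\le C(n,p)$ for every $0<p<1$.*

The equivalence follows from $\min(f,\Lambda)\le f^p\Lambda^{1-p}$ and $f^p=p(1-p)\int_0^\infty\min(f,\Lambda)\Lambda^{p-2}d\Lambda$. No $p>1$ is possible for $j\geq 1$: take the product of a flat torus with a smooth convex hypersurface in $\mathbb R^{2j+1}$ which is close to a polytope.

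**0.2.2 Corollary.** *Let $M^n$ be closed, $-1\le\sec\le K$ with $K\ge1$, and $\operatorname{diam}M\le D$. Then for all $k$ and all $\alpha>0$*

$$|V_k(M)|\le C(n,D,\alpha)\,K^\alpha .$$

Indeed, $|R^j|\le C(n)K^j$, and $M$ is covered by $C(n,D)$ unit balls. One also gets a case of the vanishing statement conjectured in [A2].

**0.2.3 Corollary.** *Let closed manifolds $M_i^n$ with $\sec\ge-1$ be within Gromov–Hausdorff distance $\varepsilon_i\to0$ of a compact Alexandrov space $X$. Assume that $\sec M_i\le\varepsilon_i^{-A}$ for some fixed $A$. Then $V_k(M_i)\to0$ for all $k>\dim X$.*

Indeed, $M_i$ is covered by $C\varepsilon_i^{-\dim X}$ balls of radius $C\varepsilon_i$. By rescaling, each of them contributes at most $C\varepsilon_i^{k-1/2}$.

**0.2.4 Remark.** Conjecture 0.1.1 itself is not proved here. It would follow from the case $p=1$ of Theorem 0.2.1. Our argument loses a constant factor on each block of scales, and so does not reach this endpoint.

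Let us describe the proof. We work with *cells*: long, anisotropic regions on which the squared distance is Euclidean up to an error $h^2$. Each cell has a weight. For a convex hypersurface a cell is a cap of height $h$, and its weight is the measure of the Gauss image.

- On a long cell of full dimension, $\int|R^j|$ is bounded by the weight (Section 2).
- If the relevant points of a cell have no additional straight direction, they lie near the fiberwise minima of an almost convex function (Section 4). Along these minima the squared distance satisfies a system of linear inequalities.
- For such a system the Monge–Ampère equation selects a much smaller cell, in which the ratio of the integral to the weight is almost as large (Section 3).

The theorem then follows by induction on the number of straight directions (Section 5).

Several ideas are borrowed. Testing a closed positive tensor against a solution of the Monge–Ampère equation is due to Serre [Se], and for $n=3$ Lemma 1.4.2 is his inequality. The iteration with a constant loss per step follows Guth [Gu]. The induction on strainers comes from [BGP], [Pet]. Concave functions of distances and their fiberwise extrema come from Perelman [Per]. Lemma 1.3.1 is a variant of the bounds on bad scales in [Gr], [LN]. The ellipsoids in Section 3.2 are defined by the logarithmic Laplace transform, as in [BE].

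### 0.3 List of notation.

- $M$ is complete and $\sec\ge-1$. Apart from the unit ball in the theorem, all distances which occur are small.
- $c(x,y)=d(x,y)^2$, and $\log_xy=\{v:\ \exp_xv=y,\ |v|=d(x,y)\}$.
- $a\lesssim b$ means $a\le Cb$, and $a\approx b$ means $a\lesssim b\lesssim a$. Constants depend only on $n$ unless stated otherwise.
- $\mu$ is the measure with density $\min(|R^j|,\Lambda)$. On arbitrary sets it denotes the outer measure. For any set $E$, the map $A\mapsto\mu(E\cap A)$ is a Borel measure.

Replacing $M$ by $M\times\mathbb R^2$, we assume throughout that $n-2j\ge2$.

## 1 Background.

### 1.1 Powers of the curvature tensor.

For a curvature tensor $S$ write $S(u,v)=S(u\wedge v;u\wedge v)$. We write $S\le S'$ if $S(u,v)\le S'(u,v)$ for all $u,v$. In the algebra of double forms $g^2(u,v)=2|u\wedge v|^2$.

For a positive definite form $A$ put $\operatorname{tr}_AS=\sum_{a<b}S(e_a,e_b)$, where the $e_a$ are $A$-orthonormal. Then $S\cdot A^{n-2}=(n-2)!\det A\,\operatorname{tr}_AS$. If $-S\le S'\le S$ then $|S'|_A\lesssim\operatorname{tr}_AS$.

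**1.1.1 Lemma.** *Let $S=R+g^2$. For every $A>0$ one has $|R^j|\lesssim\det_gA\cdot(\operatorname{tr}_AS)^{n/2}$.*

**Proof.** The form $R^j$ is a combination of squares of decomposable forms. So it suffices to estimate its value on a $2j$-plane. Up to a constant, this value is $R^j\cdot\Pi^m$, where $\Pi\le g$ is the orthogonal projection onto the complement and $m=n-2j\ge2$.

Put $t=\operatorname{tr}_AS$. Since $-S\le R\le S$, we have $|R|_A\lesssim t$. Since $g^2\le2S$, Maclaurin's inequality for the eigenvalues of $g$ relative to $A$ gives $|\Pi^m|_A\lesssim\sigma_m\lesssim\sigma_2^{m/2}\lesssim t^{m/2}$. Evaluate the product on an $A$-orthonormal basis. Q.E.D.

### 1.2 Comparison inequalities.

Toponogov's hinge theorem requires only one side to be minimizing [CE, Theorem 2.2]. Thus for $v\in\log_xy$ and any $w\in T_xM$

$$c(y,\exp_xw)\le|v-w|^2+C|v|^2|w|^2.\tag{1.2.1}$$

In particular the second derivative of $c(y,\cdot)$ along a unit speed geodesic is at most $2(1+Cc)$. Put

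$$\operatorname{def}(v,w)=|v-w|^2-c(\exp_xv,\exp_xw).$$

A *kernel* is a symmetric function $\kappa$ of two points which vanishes on the diagonal. For a probability measure $\lambda$ with masses $\lambda_i$ at finitely many points $x_i$, and for a point $o$, put

$$Q_\kappa(\lambda;o)=2\sum_i\lambda_i\kappa(x_i,o)-\sum_{i,l}\lambda_i\lambda_l\kappa(x_i,x_l).$$

If $v_i\in\log_ox_i$ then

$$Q_c(\lambda;o)=2\Big|\sum\lambda_iv_i\Big|^2+\sum\lambda_i\lambda_l\operatorname{def}(v_i,v_l)\ge-C\max|v_i|^4.\tag{1.2.2}$$

This is the inequality of Lang–Schroeder and Sturm [LS], [St].

Suppose that each point $x$ is given a *position* $b(x)$ in a Euclidean space. We call $\kappa$ *$\eta$-admissible* if $Q_\kappa(\lambda;o)\ge-\eta$ whenever $b(o)=\sum\lambda_ib(x_i)$. For $\kappa(x,x')=c(x,x')-|b(x)-b(x')|^2$ one has

$$Q_\kappa=Q_c-2\Big|\sum\lambda_ib(x_i)-b(o)\Big|^2.$$

So this kernel is $O(h^2)$-admissible on any set of diameter $O(\sqrt h)$.

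**1.2.1 Lemma.** *Let $\kappa$ be $\eta$-admissible. Let $y_0,\dots,y_k$ be positioned at the vertices of a simplex, with $|\kappa(y_a,y_b)|\le\eta$. Let $x,x',z$ be points whose positions have all barycentric coordinates $\gtrsim1$, and for which $e(\cdot)=\kappa(\cdot,y_a)$ does not depend on $a$. Then*

*(a) $e(z)\ge-C\eta$;*

*(b) $\kappa(x,z)\ge\frac12e(x)-C(e(z)^++\eta)$;*

*(c) $\kappa(x,x')\lesssim\kappa(x,z)^++\kappa(x',z)^++e(z)^++\eta$.*

**Proof.** Apply admissibility with $o=z$. For (a) use a measure on the vertices. For (b) use a measure with a small fixed mass $t$ at $x$ and the rest on the vertices. For (c) use one with mass $t$ at each of $x$ and $x'$. In (b) and (c) use (a) for $x$ and $x'$. Q.E.D.

**1.2.2 Lemma.** *Let $v_i\in\log_xy_i$ satisfy $|v_i|^2\lesssim h$ and $\operatorname{def}(v_i,v_l)\lesssim h^2$. Let $B\subset T_xM$ be convex and symmetric. Assume that every point of $B$ is within $O(h)$ of a convex combination of the $v_i$ with all weights $\gtrsim1$. Then $|\operatorname{def}(v,w)|\lesssim h^2$ for $v,w\in\frac12B$.*

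**Proof.** Give $\exp v$ the position $v$, so that $\kappa=-\operatorname{def}$. We use (1.2.2) for measures whose mean position is within $O(h)$ of the position of $o$.

For $v\in B$, (1.2.1) gives $\kappa(\exp v,y_i)\lesssim h^2$. Then (1.2.2) with $o=\exp v$ shows that $\kappa(\exp v,y_i)=O(h^2)$.

Now let $v,w\in\frac12B$. Take $o=\exp w$ and a measure with mass $\frac13$ at $\exp v$ and the rest on the $y_i$. This bounds $\kappa(\exp v,\exp w)$ from below. Take $o=x$ and masses $\frac14$ at $\exp v$ and at $\exp w$. Since $\kappa(x,\exp v)\le0$ and $\kappa(x,\exp w)\le 0$, this bounds it from above. Q.E.D.

### 1.3 Strainers and stable ranges.

A point $x$ is *$(k,\theta)$-strained at scale $\rho$* if there are points $p_{\pm1},\dots,p_{\pm k}$ at distance $\rho$ from $x$ with the following hyperbolic comparison angles at $x$: at least $\pi-\theta^2$ for the pairs $p_a,p_{-a}$, and at least $\pi/2-\theta^2$ for the other pairs [BGP].

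Comparison angles do not decrease when points are moved towards $x$ along minimizing geodesics. So the property passes to all smaller scales. For $u_a\in\log_xp_a$ there are orthonormal $e_1,\dots,e_k$ with

$$u_{\pm a}=\pm\rho e_a+O(\theta^2\rho),\qquad|\operatorname{def}(u_a,u_b)|\lesssim\theta^2\rho^2+\rho^4.\tag{1.3.1}$$

Let $S_t$ be the sphere of radius $t$ about $x$, with the metric $d/t$. Join $x$ to each $y\in S_\ell$ by a minimizing geodesic, and let $\pi_t(y)$ be its point on $S_t$. The range $[r,\ell]$ is *$\delta$-stable at $x$* if, for all $t\in[r,\ell]$, the map $\pi_t:S_\ell\to S_t$ changes distances by at most $\delta$ and has a $\delta$-dense image.

**1.3.1 Lemma.** *For every $\delta>0$ there are $N_\delta$ and $\ell_\delta$ with the following property. Let $\ell_1\le\ell_\delta$, and let $\ell_1/r_*$ be a power of $2$. For every $x$ there are numbers*

$$\ell_1\ge r_1=2\ell_2,\quad\ell_2\ge r_2=2\ell_3,\quad\dots,\quad\ell_m\ge r_m=r_*,\qquad m\le N_\delta,$$

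*all of the form $2^{-i}\ell_1$, such that every range $[r_i,\ell_i]$ is $\delta$-stable at $x$.*

**Proof.** The spaces $S_t$ form a Gromov–Hausdorff precompact family. Cover it by finitely many sets of small diameter; the empty space forms a set of its own. Let $r_i$ be the smallest admissible number for which $S_{r_i}$ and $S_{\ell_i}$ lie in one set. No set is used twice.

By comparison, the maps $\pi_t$ contract distances by a factor of at most $1-C\ell_\delta^2$. A non-contracting self-map of a compact metric space is a surjective isometry. By compactness, $\pi_{r_i}:S_{\ell_i}\to S_{r_i}$ is therefore as close as we wish to a surjective isometry. This map factors through $S_t$ by almost non-contracting maps, so the same is true of $\pi_t$. Q.E.D.

### 1.4 The linearized curvature.

For a field $\gamma$ of symmetric forms on a ball in $\mathbb R^k$ put

$$\mathcal S(\gamma)(u,v)=-\tfrac12\big(\partial_u^2\gamma(v,v)+\partial_v^2\gamma(u,u)-2\partial_u\partial_v\gamma(u,v)\big).$$

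This is the linearization of the curvature tensor at the flat metric. We will use three standard facts. First, $\mathcal S(dW\otimes dW)=\frac12(D^2W)^2$. Second, in any chart

$$R=\mathcal S(g)-\tfrac12g_{ab}\Gamma^a\Gamma^b,\qquad\Gamma^a=-\nabla^2x^a.\tag{1.4.1}$$

Third, let $\Sigma=\mathcal S(\gamma)$. Linearized normal coordinates at a point $o$ show that $\gamma$ differs by a symmetrized gradient from

$$\gamma^o(x)=-2\int_0^1t(1-t)\,\Sigma_{o+t(x-o)}(x-o,\cdot\,;x-o,\cdot)\,dt.\tag{1.4.2}$$

Averaging over $o$, one finds $o$ with $\int|\gamma^o|\lesssim\int|\Sigma|$ on the unit ball.

**1.4.1 Lemma.** *Let $\Sigma=\mathcal S(\gamma)\ge0$ on a ball, and let $U$ be smooth and convex with $|U|\lesssim1$. On any fixed smaller concentric ball, $\int\Sigma\cdot(D^2U)^{k-2}$ is bounded by a constant times the integral of $|\Sigma|$ over the whole ball.*

**Proof.** This is the argument of Chern, Levine and Nirenberg [CLN]. The form $\Sigma$ is closed in both arguments. So for a cut-off function $\chi$ and a product $T$ of $k-3$ Hessians,

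$$\int\chi\,\Sigma\cdot D^2U\cdot T=\int U\,D^2\chi\cdot\Sigma\cdot T .$$

The product of $\Sigma$ with $k-2$ non-negative symmetric forms is non-negative. Hence the right side is bounded by the integral of $I\cdot\Sigma\cdot T$ over the support of $\chi$, when the factors of $T$ are non-negative. Repeat this $k-2$ times. Q.E.D.

**1.4.2 Lemma.** *Let $|\gamma|\le1$ and $\Sigma=\mathcal S(\gamma)\ge0$ on a ball in $\mathbb R^n$. Let $f\ge0$ be continuous, with $f\le\det A\,(\operatorname{tr}_A\Sigma)^{n/2}$ for all $A>0$. Then $\int f\lesssim1$ on any fixed smaller concentric ball.*

**Proof.** Integrating by parts twice shows that $\int|\Sigma|\lesssim1$ on smaller balls. Let $\chi$ be a cut-off function, let $f_1>0$ be smooth and close to $\chi f$, and put $Z=\int f_1$. By the theorems of Brenier and Caffarelli [Br], [Ca], there is a smooth convex $U$ with bounded gradient and $\det D^2U=f_1/Z$. Take $A=D^2U$. Then

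$$\Sigma\cdot A^{n-2}\gtrsim(\det A)^{1-2/n}f^{2/n}=Z^{2/n-1}f_1^{1-2/n}f^{2/n}.$$

Integrate over the support of $\chi$, use Lemma 1.4.1, and let $f_1\to\chi f$. We get $(\int\chi f)^{2/n}\lesssim1$. Q.E.D.

## 2 Cells.

### 2.1 Cells and their coordinates.

Put $N=1000n$. All levels below are smaller than a small constant depending on $n$.

**2.1.1 Definition.** A *$k$-cell of level $h$* is a pair $(o,B)$, where $o\in M$ and $B\subset T_oM$ is a $k$-dimensional ellipsoid centered at $0$. Its semi-axes $L_1\ge\dots\ge L_k$ must satisfy $L_1^2\le h$, and one requires

$$|\operatorname{def}(v,w)|\le h^2\quad\text{for }v,w\in NB.$$

The *body* of the cell is the closed $h$-neighborhood of $\exp_oB$. Its *weight* is $\mathrm{wt}=\prod_a\min(1,h/L_a)$. The *density* of a subset $E$ of the body is $\mu(E)/\mathrm{wt}$. The cell is *$\theta$-long* if $L_k\ge h/\theta$.

A $0$-cell is a ball; it has weight $1$ and is $\theta$-long for all $\theta$. A cell of level $h$ is also a cell of any level $H\ge h$, and its weight then grows by at most $(H/h)^n$. The body is covered by $C/\mathrm{wt}$ balls of radius $Ch$, and $\mathrm{wt}^2\ge h^k$. Hence

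$$\mathrm{vol}(\text{body})\lesssim h^{n-k}\,\mathrm{wt}.\tag{2.1.1}$$

Fix now a $\theta$-long cell with $\theta$ small. Let $P$ be the span of $B$, let $\|\cdot\|$ be the norm with unit ball $B$, and let $\|\cdot\|'$ be the dual norm. Thus

$$\|b\|\le\theta|b|/h,\qquad|b|\le\theta\|b\|'/h.$$

Choose a simplex $b_0,\dots,b_k$ which is regular for $\|\cdot\|$, with center $0$ and inradius $20$. Put $y_a=\exp_ob_a$. Define $\varphi:M\to P$ and $e:M\to\mathbb R$ by

$$c(x,y_a)=|\varphi(x)-b_a|^2+e(x),\qquad a=0,\dots,k.$$

Give $x$ the position $\varphi(x)$, and $y_a$ the position $b_a$. Let $\kappa$ be $c$ minus the squared distance of the positions.

A point $x$ is *regular* if $\|\varphi(x)\|\le4$ and $\kappa(x,o)\lesssim h^2$. Only boundedly many constants will occur in this last inequality, and $\theta$ is taken small in terms of them. By Lemma 1.2.1, regular points satisfy $e(x)=O(h^2)$ and $\kappa(x,x')=O(h^2)$.

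At a regular point $x$ choose $v_a\in\log_xy_a$. Let $p_a$ be the barycentric coordinates of $\varphi(x)$, and put $\bar v=\sum p_av_a$. Define a linear map $J:P\to T_xM$ by $v_a=J(b_a-\varphi(x))+\bar v$. Then

$$|\bar v|\lesssim h,\qquad\|J^*Jb-b\|'\lesssim h^2\|b\|,\qquad\|J^*\bar v\|'\lesssim h^2.\tag{2.1.2}$$

Indeed, (1.2.2) for the measure $(p_a)$ gives the first estimate and $\operatorname{def}(v_a,v_b)=O(h^2)$, which is the second one. The third follows by expanding $|v_a|^2=|b_a-\varphi(x)|^2+e(x)$.

Let $w^\perp$ be the component of $w\in T_xM$ orthogonal to the image of $J$. With a large constant $C_0$ put

$$|w|_*=|w^\perp|+h\|J^*w\|,\qquad q(w)=(1+C_0h)|w|^2-|J^*w|^2.$$

By (2.1.2), $|w|^2-|J^*w|^2=|w^\perp|^2+O(h^2\|J^*w\|^2)$. Also $h|w|^2\lesssim|w|_*^2\lesssim|w|^2$, and so $|q(w)|\lesssim|w|_*^2$.

**2.1.2 Lemma.** *Let $x$ be regular, $|w|_*\lesssim h$, $\|J^*w\|\le10$, and $x'=\exp_xw$. Then $\operatorname{def}(v_a,w)\lesssim h^2$. Moreover there are a number $\varepsilon(w)\ge0$ and a constant $c_1>0$ such that:*

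*(a) $\varphi(x')=\varphi(x)+J^*w+\zeta$, where $\|\zeta\|'\lesssim\varepsilon(w)\lesssim h|w|_*$;*

*(b) $e(x')\le e(x)-2\langle\bar v,w\rangle+q(w)-c_1\varepsilon(w)$;*

*(c) if $y$ is regular, $v\in\log_xy$ and $b=\varphi(y)-\varphi(x)$, then*

$$\kappa(y,x')\le\kappa(y,x)-2\langle v-Jb,w\rangle+q(w)+C\|b-J^*w\|\,\varepsilon(w).$$

**Proof.** Put $\hat c_a=c(x,y_a)-2\langle v_a,w\rangle+(1+C_0h)|w|^2$ and $\varepsilon_a(w)=\hat c_a-c(x',y_a)$. By (1.2.1), $\varepsilon_a\ge0$, and $t\mapsto\varepsilon_a(tw)$ is convex. Let $\varepsilon=\sum\varepsilon_a$. A direct computation gives

$$\hat c_a=|\varphi(x)+J^*w-b_a|^2+\hat e,\qquad\hat e=e(x)-2\langle\bar v,w\rangle+q(w)=O(h^2).$$

Let $\hat p_a\gtrsim1$ be the barycentric coordinates of $\varphi(x)+J^*w$. Subtracting the equations for different $a$ gives $\|\zeta\|'\lesssim\varepsilon$. Averaging them gives $e(x')=\hat e-\sum\hat p_a\varepsilon_a-|\zeta|^2$, which proves (b).

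By (1.2.2) at $x'$ for the measure $(\hat p_a)$, we have $\sum\hat p_a\varepsilon_a\le\hat e+Ch^2\lesssim h^2$. This bounds $\operatorname{def}(v_a,w)$. By convexity along rays it also gives $\varepsilon(w)\lesssim h|w|_*$. Finally (c) follows from (a) and (1.2.1). Q.E.D.

For regular points put

$$d_*(x,x')=\big(\kappa(x,x')^+\big)^{1/2}+h\|\varphi(x)-\varphi(x')\|.$$

**2.1.3 Lemma.** *(a) In Lemma 2.1.2 one has $d_*(x,x')\lesssim|w|_*$, and $x'$ is regular if $\|\varphi(x')\|\le4$. The body consists of regular points with $\|\varphi\|\le2$.*

*(b) If $x,x'$ are regular and $w\in\log_xx'$, then Lemma 2.1.2 applies to $w$, and $|w|_*\approx d_*(x,x')$. Moreover $d_*\lesssim d$, $|\varphi(x)-\varphi(x')|\le2d(x,x')$, and $d_*$ satisfies the triangle inequality up to a constant factor.*

*(c) In Lemma 2.1.2(c) one has $\|J^*(v-Jb)\|'\lesssim h^2$ and $|v-Jb|^2=\kappa(x,y)+O(h^2\|b\|)$. The functions $e$ and $\kappa(y,\cdot)$ are $O(h)$-Lipschitz for $d_*$.*

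*(d) If $x$ is regular and $\|b\|\le3$, there is a regular point $\hat x$ with $d_*(x,\hat x)\lesssim h\|b-\varphi(x)\|$ and $|\varphi(\hat x)-b|\lesssim\theta h\|b-\varphi(x)\|$.*

*(e) For $0<\tau\le1$, a set of regular points with $\|\varphi\|\le3$ splits into $C\tau^{-C}$ parts of $d_*$-diameter at most $\tau h$.*

**Proof.** By Lemma 2.1.2(a),

$$|w|^2-|\varphi(x')-\varphi(x)|^2=|w^\perp|^2+O\big(h\|J^*w\||w|_*+\theta^2|w|_*^2\big).$$

The left side is at least $\kappa(x,x')$, with equality if $w$ is minimizing. Together with Lemma 1.2.1(c), this gives the first sentence of (a). The points $\exp_ov$, $v\in B$, are regular by the definition of a cell, and the second sentence follows.

For (b), apply (1.2.2) at $x$ to a measure with a fixed mass at $x'$, the rest on the vertices, and mean position $\varphi(x)$. This gives $w=J(\varphi(x')-\varphi(x))+O(h)$, so Lemma 2.1.2 applies. The displayed formula now gives $|w|_*\approx d_*$. For three points, let $w,w''$ be minimizing vectors from the middle point to the other two, $x$ and $x''$. By (1.2.1) and Lemma 2.1.2(a), $\kappa(x,x'')\lesssim(|w|_*+|w''|_*)^2$.

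Part (c) follows from Lemma 2.1.2 and (2.1.2). For (d) take $\hat x=\exp_xw$, where $w^\perp=0$ and $J^*w=b-\varphi(x)$.

For (e), first split the set so that in each part $\varphi$ is $\tau$-close, in the norm $\|\cdot\|$, to a fixed $b$. The corresponding points $\hat x$ lie in a ball of radius $Ch$. By the Bishop–Gromov inequality this ball is covered by $C\tau^{-n}$ balls of radius $\tau h$. Q.E.D.

### 2.2 Barycenters.

A *barycenter* of a measure $\lambda$ is a minimum point $\bar x$ of $f=\sum\lambda_ic(\cdot,x_i)$. By (1.2.1), any $w_i\in\log_{\bar x}x_i$ satisfy $\sum\lambda_iw_i=0$. Every point of a minimizing geodesic is a barycenter of its endpoints.

**2.2.1 Lemma.** *Let $x_0$ and the $x_i$ be regular, with $\|\varphi\|\le3$. Then $\bar x$ is regular and*

$$\sum\lambda_i|w_i|_*^2\lesssim\sum\lambda_id_*(x_0,x_i)^2.$$

**Proof.** Denote the two sums by $T^2$ and $S^2$. Let $\bar\varphi$ and $V$ be the mean and the variance of the points $\varphi(x_i)$ in the Euclidean space $P$. Take $w_i^0\in\log_{x_0}x_i$ and evaluate $f$ at $\exp_{x_0}(\sum\lambda_iw_i^0)$. By (1.2.1) and Lemma 2.1.2(a),

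$$f(\bar x)\le V+CS^2.$$

Put $\beta_a=c(\bar x,y_a)-|\bar\varphi-b_a|^2$. Averaging (1.2.1) at $\bar x$ gives $\sum\lambda_ic(x_i,y_a)\le c(\bar x,y_a)+f(\bar x)+Ch^2$. Hence $\beta_a\ge-Ch^2$.

Give $\bar x$ the position $\bar\varphi$ for a moment. Admissibility at $x_i$, for a measure on $\bar x$ and the vertices, gives

$$\sum_a\beta_a\le C\big(c(\bar x,x_i)-|\bar\varphi-\varphi(x_i)|^2\big)+C'h^2.$$

Averaging over $i$ we get $\beta_a=O(h^2)$. Thus $\|\varphi(\bar x)-\bar\varphi\|'\lesssim h^2$, and $\kappa(\bar x,x_i)\lesssim h^2$ for some $i$. By Lemma 1.2.1(c), $\bar x$ is regular.

Now $J^*w_i=\varphi(x_i)-\bar\varphi-(\zeta_i-\bar\zeta)$, where $\|\zeta_i\|'\lesssim h|w_i|_*$ and $\bar\zeta=\sum\lambda_i\zeta_i$. Therefore

$$h^2\sum\lambda_i\|J^*w_i\|^2\lesssim S^2+\theta^4T^2,\qquad\sum\lambda_i|J^*w_i|^2\ge V-CST.$$

Since $\sum\lambda_i|w_i|^2=f(\bar x)$, it follows that $T^2\lesssim S^2+ST+\theta^4T^2$. Q.E.D.

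### 2.3 Change of the level.

**2.3.1 Proposition.** *Let $\theta$ be small, $h\le\theta$ and $s\le\theta h$. Let $E$ be a subset of the body of a cell of level $h$ and of dimension at most $k$. Assume that every point of $E$ is $(k,\theta)$-strained at scale $s/\theta$. Then there is a $C\theta$-long $k$-cell of level $s$ whose body contains a subset of $E$ of density at least $(s/h)^C$ times the density of $E$.*

**Proof.** It suffices to produce a cell of level $Cs$. Bounded factors can be absorbed into powers of $s/h$.

*Step 1.* Put $H=h$. As long as the shortest remaining axis has length $L<H^3/s^2$, remove it and replace $H$ by $C\max(H,L)$. The body can only grow. We end with a cell of dimension $i\le k$ and level $H$, where $H\le h(h/s)^C$ and $H\lesssim\sqrt h$. All of its axes are at least $H^3/s^2$, so it is $\theta^2$-long.

Put $t=s^2/H^2$. By Lemma 2.1.3(e) we may assume that the $d_*$-diameter of $E$ is at most a small constant times $tH$. Fix $x\in E$.

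*Step 2.* Let $v_a$ and $J$ be taken at $x$, and let $u_b$ be the vectors in (1.3.1) with $\rho=s/\theta\le H$. We have $\operatorname{def}(u_b,u_{b'})\lesssim s^2$. The deficits of the pairs $(v_a,v_{a'})$ and $(v_a,u_b)$ are at most $CH^2$, by (2.1.2) and Lemma 2.1.2.

The semiconcavity of $c$ gives $\operatorname{def}(tv_a,w)\le t(\operatorname{def}(v_a,w)+CH^2)$ for minimizing $w$ of length $O(\sqrt H)$. Hence all deficits among the vectors $tv_a$ and $u_b$ are at most $Cs^2$. Also $|t\bar v|\lesssim s$.

Choose a $(k-i)$-dimensional subspace of the span of the $e_b$ which is orthogonal to the image of $J$. Let $B_0$ be its ball of radius $\rho$, and let $B_1$ be the ellipsoid of the remaining axes. By Lemma 1.2.2, a small fixed multiple $B'$ of the ellipsoid spanned by $tJB_1$ and $B_0$ defines a $k$-cell of level $Cs$ at $x$. It is $C\theta$-long, because $tL_a\ge H/1\ge\rho$ for the remaining axes. Its weight is at most $(h/s)^C$ times the original one.

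*Step 3.* Let $x'\in E$, and write $w\in\log_xx'$ as $Jb+w^\perp$. Then $Jb\in B'$ and $|w^\perp|\le s$. By (1.2.1), $d(x',\exp_xJb)\lesssim s$. So $x'$ lies in the new body. Q.E.D.

### 2.4 Cells of full dimension.

**2.4.1 Proposition.** *For small $\theta$, the body of a $\theta$-long $n$-cell has density $\lesssim1$.*

**Proof.** Here $w^\perp=0$, so $\varphi$ is injective on regular points by Lemma 2.1.2(a). The map $\varphi\circ\exp_o$ is close to the identity. Hence $\varphi$ is a homeomorphism from the set of regular points with $\|\varphi\|\le7/2$ onto $\frac72B$.

Replace the functions $c(\cdot,y_a)$ by their Greene–Wu smoothings $\tilde c_a$ [GW]. These converge uniformly and keep the upper bound on the Hessian up to an arbitrarily small error. Their gradients are arbitrarily close to convex combinations of the vectors $-2v_a$ at a nearby point. Two choices of $v_a$ differ by $O(h)$, because $|\bar v|\lesssim h$ for every choice. So the first two estimates in (2.1.2) persist.

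Define $\varphi$ and $e$ using the $\tilde c_a$. Then $\varphi$ is a smooth chart onto $3B$, and

$$g-|d\varphi|^2=O(h^2\|d\varphi\|^2),\qquad|de|\lesssim h.$$

Put $E_a=2(1+C_0h)g-\nabla^2\tilde c_a\ge0$ and $E=\sum E_a$. The Hessians of the components of $\varphi$ in an orthonormal basis of $P$ lie between $\pm C\theta E/h$. Moreover

$$\nabla^2e=-\sum p_aE_a+O(h^2\|d\varphi\|^2).$$

The Hessian of $e$ in the chart differs from $\nabla^2e$ by at most $C\theta E$. Therefore $W=(Ch^2\|\varphi\|^2-e)/h$ is convex in the chart, with $|W|\lesssim h$ and

$$D^2W\gtrsim E/h+h\|d\varphi\|^2\gtrsim E/h+g.$$

By (1.4.1),

$$0\le R+g^2\le\mathcal S(\gamma),\qquad\gamma=g-|d\varphi|^2+C\,dW\otimes dW.$$

In linear coordinates $z$ in which $B$ is the unit ball, $|\gamma|\lesssim h^2$ on $\frac52B$, and $\det g\approx\prod L_a^2$. Lemmas 1.1.1 and 1.4.2 give $\int_{2B}|R^j|\det g\,dz\lesssim h^n$, with the ball $2B$ slightly enlarged if necessary. Thus the integral of $|R^j|$ over the body is $\lesssim h^n/\prod L_a=\mathrm{wt}$. Q.E.D.

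## 3 Kernels on convex sets.

In this section $1\le k\le n$. Kernels are Borel functions on convex subsets of $\mathbb R^k$, and each point is its own position. We write $Q_\kappa(\lambda)$ when $o$ is the mean of $\lambda$, and $Q_\kappa(\Delta)$ when $\lambda$ is uniform on the vertices of a simplex $\Delta$. Dilations of simplices and ellipsoids are taken about their centers.

A kernel is *$\eta$-straight* if it is $\eta$-admissible and $Q_\kappa(\lambda)\le\eta$ for all two-point measures $\lambda$. A *gauge* is a kernel of the form $\langle V(b)-V(b'),b-b'\rangle$, where $V$ is a Borel map to $\mathbb R^k$. For a gauge $Q\equiv0$.

### 3.1 An inequality of Harnack type.

**3.1.1 Lemma.** *Let $\kappa$ be $\eta$-straight on a simplex $\Delta$, with $Q_\kappa(\Delta)\le\eta$. Then on $\frac12\Delta$ the kernel $\kappa$ is a gauge plus $O(\eta)$.*

**Proof.** Let $y_a$ be the vertices. Choose $V$ first at the vertices and then at the other points, by solving linear equations. After subtracting this gauge we have $\kappa(y_a,y_b)=0$, and $e(b)=\kappa(b,y_a)$ does not depend on $a$. At the center of $\Delta$ we have $e=O(\eta)$.

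Let $z$ have barycentric coordinates $\gtrsim1$ and $e(z)=O(\eta)$. Let $z'=(1-t)z+ty_a$ with $t\le\frac12$. Straightness gives

$$(1-t)\kappa(z,z')+te(z')\le t(1-t)e(z)+\eta.$$

By Lemma 1.2.1(a),(b) it follows that $e(z')$ and $\kappa(z,z')$ are $O(\eta)$.

Every point of $\frac12\Delta$ is reached from the center by $k+1$ such moves. Now use Lemma 1.2.1(b),(c). Q.E.D.

### 3.2 Selection of an ellipsoid.

Let $B$ be the unit ball of $\mathbb R^k$. We denote Lebesgue measure by $|\cdot|$.

**3.2.1 Proposition.** *There is a constant $C=C(n)$, and for every large $K$ there is a constant $C_K$, with the following property. Let $\kappa$ be $\eta$-straight on $10B$ with $|\kappa|\le A$. Let $m$ be convex on $10B$ with $|m|\le1$. Let $\nu$ be a probability measure on $B$. Then there are an ellipsoid $\mathcal E$ and a simplex $\Delta$ such that:*

*(a) $N\mathcal E\subset2B$ and $\operatorname{diam}(N\mathcal E)\le K^{-1/2}$;*

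*(b) on $N\mathcal E$ the function $m$ exceeds one of its supporting affine functions by at most $1/K$;*

*(c) $\nu(\mathcal E)\ge C^{-1}K^{-k}/|\mathcal E|$;*

*(d) $10\mathcal E\subset\frac12\Delta$, $\Delta\subset\frac N4\mathcal E$, and $Q_\kappa(\Delta)\le(CA+C_K\eta)/K^2$.*

The essential point is that $C$ does not depend on $K$.

**Proof.** *Step 1: passage to a limit.* Fix $K$, and suppose that the statement fails with $C_K=i$ for $i=1,2,\dots$. Normalize the counterexamples by $CA_i+i\eta_i=1$. We may assume that $m_i\to m$ locally uniformly and $\nu_i\to\nu$ weakly.

Average $\kappa_i(Tb,Tb')$ over affine maps $T$, using a fixed smooth density supported at distance much less than $1/K$ from the identity. Off the diagonal, a subsequence of the averages converges smoothly to a kernel $\kappa$ on $9B$. It is $0$-straight and satisfies $|\kappa|\le A:=1/C$.

We will find $\mathcal E$ and $\Delta$ for the limit data such that $Q_\kappa(\Delta)\lesssim A/K^2$. All inclusions and inequalities in (a)–(d) will hold with room to spare, and $\mathcal E$ will be open with axes $\gtrsim1/K$. For large $i$, the same $\mathcal E$ and some simplex $T\Delta$ then serve for the $i$-th counterexample, provided $C$ is large. This is a contradiction.

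*Step 2: the limit kernel.* Straightness says that $\kappa(b,b')/|b-b'|$ is additive along lines. Hence on $5B$

$$\kappa(b,b')=\int_0^1\gamma_{b+t(b'-b)}(b'-b)\,dt,\qquad\gamma_b(v)=\frac d{dt}\Big|_{t=0}\frac{\kappa(b-v,b+tv)}{1+t}.$$

Here $\gamma_b$ is even and $2$-homogeneous, and it is smooth in $(b,v)$ for $v\ne0$. Apply admissibility to the points $b\pm tu$, $b\pm tv$ and let $t\to0$. This gives

$$\gamma_b(u+v)+\gamma_b(u-v)\le2\gamma_b(u)+2\gamma_b(v).$$

The same inequality for the pair $u+v,u-v$ is the reverse one. So $\gamma_b$ is a quadratic form.

Put $\Sigma=\mathcal S(\gamma)$. A symmetrized gradient contributes a gauge to $\kappa$. So in computing $Q_\kappa(\lambda)$ we may replace $\gamma$ by (1.4.2). For $\lambda$ supported at points $o+u_i$ close to its mean $o$, this gives

$$Q_\kappa(\lambda)=\tfrac13\sum\lambda_i\lambda_l\Sigma_o(u_i,u_l)+o(\max|u_i|^4).$$

Taking planar configurations we get $\Sigma\ge0$.

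Integrate the formula for $\gamma_b(v)$ against a test function $\chi(b)$ and a smooth weight in $v$, and integrate by parts. This gives $|\int\chi\gamma|\lesssim A\|\chi\|_{C^1}$. Two more integrations by parts, together with $\Sigma\ge0$, give $\int_{4B}|\Sigma|\lesssim A$.

*Step 3: a family of ellipsoids.* By Brenier's theorem [Br] there is a convex function $U_1$ with $\partial U_1\subset B$ and $\nu(X)\lesssim|\partial U_1(X)|$ for all Borel sets $X$. Put $U=U_1+m+|b|^2$ on $3B$. Let $U^*$ be its Legendre transform, and let $C_1$ exceed its Lipschitz constant. Define

$$U_K(b)=\frac1K\log\int_{|p|\le C_1}e^{K(\langle p,b\rangle-U^*(p))}dp.$$

This function is smooth and convex with bounded gradient. Its Hessian is $K$ times the covariance of the log-concave probability measure $\pi_b$ whose density is proportional to the integrand.

We recall a standard fact [BGVV]. A log-concave probability density with identity covariance has maximum $\approx1$, and it is at most $Ce^{-|p-p_0|/C}$, where $p_0$ is a maximum point.

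For $b\in2B$ the density of $\pi_b$ is maximal at any $p_b\in\partial U(b)$. Put

$$\mathcal F_b=b+\{v:\ D^2U_K(b)(v,v)<c_2/K\},$$

with a small constant $c_2$. The standard fact has two consequences.

- The Hessian of $U_K$ is constant on $\mathcal F_b$ up to a bounded factor. Indeed, $\pi_{b+v}$ is obtained from $\pi_b$ by the small exponential tilt $e^{K\langle p,v\rangle}$.
- On $\mathcal F_b$ the function $U$ exceeds its supporting function at $b$ by at most $1/(100K)$. Indeed, the excess at $b+v$ is $\sup_p\big(\langle p-p_b,v\rangle-U^*(p)+\langle p,b\rangle-U(b)\big)$. This is $O(1/K)$, and by convexity we may shrink the ellipsoid.

The second property passes to each summand of $U$. For $\mathcal E_b=\mathcal F_b/(2N)$ and $b\in\frac32B$ it gives (a) and (b). It also gives $\nu(\mathcal E_b)\lesssim|\partial U_1(\mathcal E_b)|\lesssim K^{-k}/|\mathcal E_b|$. The axes of $\mathcal E_b$ are $\gtrsim1/K$.

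*Step 4: the choice of $b$.* For $b\in\frac32B$ put

$$\omega(b)=\det D^2U_K(b)\approx K^{-k}|\mathcal E_b|^{-2},\qquad\beta(b)=\nu(\mathcal E_b)/|\mathcal E_b|.$$

Let $a(b)$ be the mean of $\operatorname{tr}_{D^2U_K}\Sigma$ over $\mathcal F_b$; for $k=1$ it is zero. By Step 3, Fubini's theorem and Lemma 1.4.1,

$$\beta\lesssim\omega,\qquad\int\beta\gtrsim1,\qquad\int\omega\lesssim1,\qquad\int\omega a\lesssim A.$$

The set where $\beta/\omega$ is very small carries a small part of $\int\beta$. So does the set where $a/A$ is very large. Hence there is $b$ with $\beta(b)\gtrsim\omega(b)$ and $a(b)\lesssim A$. The first inequality is (c).

In coordinates in which $\mathcal F_b$ is the unit ball, the second inequality says that $\int|\Sigma|\lesssim A/K^2$. Replace $\gamma$ by a field (1.4.2) with $\int|\gamma^o|\lesssim A/K^2$. Take the simplex which is regular with respect to $\mathcal E_b$ and circumscribed about $50\mathcal E_b$, and average $Q_\kappa$ over its small affine perturbations. The average is $\lesssim\int|\gamma^o|$. So one of these simplices satisfies (d). Q.E.D.

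## 4 Descent through a stable range.

Fix a small $\theta'>0$. In this section we consider the following situation.

$(*)$ *$E$ is a subset of the body of a $\theta$-long $k$-cell of level $\ell$, where $\theta\le\delta$. For every $x\in E$ the range $[r,\ell]$ is $\delta$-stable at $x$, and $x$ is not $(k+1,\theta')$-strained at scale $\ell/(10n)$.*

Here $\delta$ is small in terms of $\theta'$, and $\ell$ is small in terms of $\delta$. We use the notation of Section 2.1 with $h=\ell$. Constants may now depend on $\theta'$. A dependence on $\delta$ is indicated by a subscript, and $o(1)$ refers to $\delta\to0$.

### 4.1 An almost convex function with a definite slope.

**4.1.1 Proposition.** *In the situation $(*)$, the set $E$ is a union of at most $C_\delta$ sets $E'$ of $d_*$-diameter at most $\delta^2\ell$. For each of them there is a continuous function $u$ on the set $\Omega^+$ of regular points within $d_*$-distance $\delta^{3/4}\ell$ of $E'$, with the following properties.*

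*(i) The function $u$ is $O(1)$-Lipschitz for $d_*$.*

*(ii) For every $z\in\Omega^+$ there is $\xi\in T_zM$ such that for all $z'\in\Omega^+$ and $w\in\log_zz'$*

$$u(z')\ge u(z)+\langle\xi,w\rangle-C|w|_*^2/\ell+C^{-1}\sqrt\delta\,\varepsilon(w)/\ell.$$

*(iii) For $x\in E'$ and $x'\in\Omega^+$*

$$u(x')\ge u(x)+C^{-1}d_*(x,x')-C\big(\ell\|\varphi(x')-\varphi(x)\|+r\big).$$

**Proof.** *Step 1: a finite family of functions.* By Lemma 2.1.3(e) we may assume that $E$ has $d_*$-diameter at most $\delta^2\ell$. Fix $x_*\in E$. Split the union of $\{x_*\}$ and of the spheres of radius $\ell$ about the points of $E$ into $C_\delta$ classes of $d_*$-diameter at most $\delta\ell$. Choose a point $\hat y$ in each class and put

$$F_{\hat y}=\big(\kappa(\hat y,\cdot)+\sqrt\delta\,e\big)/(2\ell).$$

Let $F=F_{\hat y}$. Let $z$ be regular, with $\|\varphi(z)-\varphi(x_*)\|\lesssim\delta^{3/4}$. Let $|w|_*\lesssim\ell$ and $\|J^*w\|\lesssim\delta^{3/4}$. By Lemma 2.1.2(b),(c),

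$$F(\exp_zw)\le F(z)+\langle\xi_z,w\rangle+(1+\sqrt\delta)\frac{q(w)}{2\ell}-\frac{c_1\sqrt\delta\,\varepsilon(w)}{4\ell}.\tag{4.1.1}$$

By Lemma 2.1.3(c), $|\xi_z|^2=\kappa(\hat y,z)/\ell^2+o(1)$ and $|J^*\xi_z|=o(1)$. Consequently every convex combination $u$ of the functions $-F_{\hat y}$ satisfies (i) and (ii).

*Step 2: a quadratic form.* Fix $x\in E$. Call a point $y$ with $d(x,y)=\ell$ *vertical* if $|\varphi(y)-\varphi(x)|\le C_2\delta\ell$, where $C_2$ is a large constant. For vertical points put

$$\langle y,y'\rangle=1-c(y,y')/(2\ell^2).$$

Suppose that vertical points exist. Choose one of them, $y_i$, in each class that contains one. Let the probability vector $\lambda$ minimize $\sum\lambda_i\lambda_l\langle y_i,y_l\rangle=Q_c(\lambda;x)/(2\ell^2)$. We claim that the minimum exceeds a constant $c_0=c_0(\theta')>0$.

Assume that it does not. Take $v_i\in\log_xy_i$, with mean $\bar w$. By (1.2.2), $|\bar w|^2$ and $\sum\lambda_i\lambda_l|\operatorname{def}(v_i,v_l)|$ are $O(c_0\ell^2)$. Let $f$ be a unit eigenvector for the top eigenvalue of the covariance of the $v_i$. Put

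$$\lambda_i^\pm=\lambda_i\big(1\pm\langle v_i-\bar w,f\rangle/(4\ell)\big),\qquad w_\pm=\sum\lambda_i^\pm v_i,\qquad x_\pm=\exp_xw_\pm.$$

The three probability vectors are comparable. Also $w_++w_-=2\bar w$ and $|w_+-w_-|\ge\ell/(3n)$. We have

$$Q_c(\lambda^\pm;x_\pm)+2\sum\lambda_i^\pm\operatorname{def}(w_\pm,v_i)=\sum\lambda_i^\pm\lambda_l^\pm\operatorname{def}(v_i,v_l)\lesssim c_0\ell^2.$$

All terms on the left are at least $-C\ell^4$. Let $V$ be the variance of the $v_i$ under $\lambda^-$. It follows that

$$V+|w_+-w_-|^2-Cc_0\ell^2\le\sum\lambda_i^-c(x_+,y_i)\le V+c(x_+,x_-)+C\sqrt{c_0}\,\ell^2.$$

For the second inequality use (1.2.1) at $x_-$, where by (1.2.2) the mean of the logarithms of the $y_i$ is $O(\sqrt{c_0}\,\ell)$.

So for small $c_0$ the comparison angle of $x_+,x_-$ at $x$ is as close to $\pi$ as we wish, and $d(x,x_\pm)\ge\ell/(10n)$. Moreover $|\varphi(x_\pm)-\varphi(x)|\lesssim\delta\ell$.

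Add the $2k$ points $\exp_x(\pm(\ell/\theta)Je_a)$, where the $e_a$ form an orthonormal basis of $P$. All these points are regular, so their squared distances are those of their positions up to $O(\ell^2)$. Hence the comparison angles involving the added points are within $o(1)$ of $\pi$ or $\pi/2$. Thus $x$ is $(k+1,\theta')$-strained at scale $\ell/(10n)$, which contradicts $(*)$.

By the claim and the minimality of $\lambda$,

$$\sum\lambda_i\langle y_i,y'\rangle\ge c_0-o(1)\quad\text{for all vertical }y'.\tag{4.1.2}$$

*Step 3: slopes at small scales.* Let $x'$ satisfy

$$t:=d(x,x')\in[2r,\sqrt\delta\,\ell],\qquad|\varphi(x')-\varphi(x)|\le\delta t.\tag{4.1.3}$$

By stability, $x'$ is within $\delta t$ of some $\pi_t(y')$. By Lemma 2.1.2(a), $y'$ is vertical. Let $y$ be any vertical point, and let $F$ be the function of its class. We claim that

$$F(x')\le F(x)-t\langle y,y'\rangle+o(t).\tag{4.1.4}$$

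On $B(x,3t)$ we have $|\xi_z|=1+o(1)$, so $F$ is $(1+o(1))$-Lipschitz there. Put $p=\exp_x(-t\xi_x/|\xi_x|)$. By (4.1.1), $F(p)\le F(x)-t+o(t)$. Hence $d(x,p)=t+o(t)$, and $p$ is within $o(t)$ of some $\pi_t(y_1)$.

By (4.1.1), the function $s\mapsto F(\pi_s(y_1))-(1+o(1))s^2/(2\ell)$ is concave. Since $F(x)=\ell/2+o(\ell)$, we get $F(y_1)\le o(\ell)$. Since $|J^*\xi_x|=o(1)$, we also have $|\varphi(y_1)-\varphi(x)|=o(\ell)$. Together these give $d(y_1,y)=o(\ell)$. By stability,

$$c(p,x')=t^2c(y,y')/\ell^2+o(t^2).$$

Take $v\in\log_px$ and $v'\in\log_px'$. We have $F(x)\ge F(p)+t-o(t)$ and $|\xi_p|=1+o(1)$, so (4.1.1) forces $\xi_p=v/t+o(1)$. By (1.2.1), $\langle v,v'\rangle\le\frac12c(p,x')+o(t^2)$. Hence $F(x')\le F(p)+c(p,x')/(2t)+o(t)$. This is (4.1.4).

*Step 4: conclusion.* Put $u=-\sum\lambda_iF_{\hat y_i}$, where $\hat y_i$ represents the class of $y_i$. If there are no vertical points, then no $x'$ satisfies (4.1.3), and we take for $u$ any of the functions $-F_{\hat y}$. By (4.1.2) and (4.1.4), $u(x')\ge u(x)+c_0t/2$ under (4.1.3).

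This remains true after rounding $\lambda$ to one of $C_\delta$ fixed probability vectors. Split $E$ according to the rounded vector.

Now let $x'\in\Omega^+$ be arbitrary, and put $\Delta=\ell\|\varphi(x')-\varphi(x)\|$. Lemma 2.1.3(d) gives a point $x''$ with $d_*(x',x'')\lesssim\Delta$ and $|\varphi(x'')-\varphi(x)|\lesssim\theta\Delta$. Either $x''$ satisfies (4.1.3), or $d(x,x'')\lesssim\Delta+r$. In both cases (iii) follows from (i). Q.E.D.

### 4.2 The set of low points.

Replace $E$ by one of the sets $E'$. Fix $x_*\in E$ and put $\varphi_*=\varphi(x_*)$. Let $\Omega$ be the compact set

$$\Omega=\{x:\ \|\varphi(x)-\varphi_*\|\le\delta,\ \kappa(x,x_*)\le\delta^2\ell^2\}\subset\Omega^+.$$

Put $\tilde u=u+K_1\ell\|\varphi-\varphi_*\|^2$. The constant $K_1=K_1(\theta')$ is chosen in the proof of Lemma 4.2.1, and then $\delta$ is taken so small that $K_1\delta^{3/4}\le1$. So (i) and (iii) hold for $\tilde u$ with constants independent of $K_1$. Define

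$$m(b)=\min\Big\{\sum\lambda_i\tilde u(x_i):\ x_i\in\Omega,\ \sum\lambda_i\varphi(x_i)=b\Big\}.$$

This function is convex. By Lemma 2.1.3(d) it is finite on a $\|\cdot\|$-ball of radius $\approx\delta$ about $\varphi_*$, and its oscillation is $O(\delta\ell)$. So its supporting affine functions at points with $\|b-\varphi_*\|\lesssim\delta^2$ are $O(\ell)$-Lipschitz for $\|\cdot\|$.

Let $r\le h\lesssim\delta^2\ell$, and let $\mathcal A$ be such a supporting function. A point $x\in\Omega$ is *low* if $\tilde u(x)\le\mathcal A(\varphi(x))+O(h)$. Let $x_0\in E$ and $\varphi_0=\varphi(x_0)$. Since $\tilde u(x_0)\ge\mathcal A(\varphi_0)$, property (iii) gives for low points

$$d_*(x_0,x)\lesssim\ell\|\varphi(x)-\varphi_0\|+h.\tag{4.2.1}$$

In particular, a low point with $|\varphi(x)-\varphi_0|\lesssim h$ is within distance $O(h)$ of $x_0$.

**4.2.1 Lemma.** *Let $\lambda$ be a measure on low points $x_i$, and put $\bar\varphi=\sum\lambda_i\varphi(x_i)$. Assume that $\|\bar\varphi-\varphi_0\|\lesssim\delta^2$ and $\ell\|\bar\varphi-\varphi_0\|^2\lesssim h$. Then every barycenter $\bar x$ of $\lambda$ is low, and $|\varphi(\bar x)-\bar\varphi|\lesssim h$.*

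**Proof.** By Lemma 2.2.1, $\bar x\in\Omega^+$. Put $G=\sum\lambda_i\varepsilon(w_i)$ and $V=\sum\lambda_i\|\varphi(x_i)-\bar\varphi\|^2$. By Lemma 2.1.2(a),

$$|\varphi(\bar x)-\bar\varphi|\lesssim\theta G/\ell,\qquad\|\varphi(\bar x)-\bar\varphi\|\lesssim\theta^2G/\ell^2\lesssim\theta^2.$$

By Lemma 2.2.1 and (4.2.1), $\sum\lambda_i|w_i|_*^2\le C\ell^2V+O(\ell h)$. Average (ii) at $z=\bar x$, and add the quadratic term of $\tilde u$. We get

$$\sum\lambda_i\tilde u(x_i)\ge\tilde u(\bar x)+(K_1-C)\ell V+\big(C^{-1}\sqrt\delta-CK_1\theta^2\big)G/\ell-O(h).$$

Choose $K_1\ge C$. Since $\theta\le\delta$, it follows that

$$\tilde u(\bar x)+(2C)^{-1}\sqrt\delta\,G/\ell\le\mathcal A(\bar\varphi)+O(h).$$

By (iii), $d_*(\bar x,x_0)\lesssim\delta^2\ell$, so $\bar x\in\Omega$. Hence $\tilde u(\bar x)\ge\mathcal A(\varphi(\bar x))\ge\mathcal A(\bar\varphi)-C\theta^2G/\ell$. Comparing the last two inequalities gives $\sqrt\delta\,G\lesssim h\ell$. Both assertions follow. Q.E.D.

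For $\|b-\varphi_*\|\lesssim\delta^2$ let $\sigma(b)$ be a barycenter of a measure which realizes $m(b)$. We make $\sigma$ constant on the cubes of a very fine grid. Then $\sigma$ is a Borel map, and the estimates below are not affected.

Call an ellipsoid $\mathcal E\subset P$ *adapted to $h$* if:

- $\mathcal E$ meets $\varphi(E)$, and $N\mathcal E$ lies within $\|\cdot\|$-distance $O(\delta^2)$ of $\varphi_*$;
- the $\|\cdot\|$-diameter of $N\mathcal E$ is at most $\sqrt{h/\ell}$;
- on $N\mathcal E$ the function $m$ exceeds a supporting function $\mathcal A$ by at most $h$.

**4.2.2 Lemma.** *Let $\mathcal E$ be adapted to $h$. Then $|\varphi(\sigma(b))-b|\lesssim h$ on $N\mathcal E$, and the set $\sigma(N\mathcal E)$ has diameter $O(\sqrt h)$. Every $x\in E$ with $\varphi(x)\in\mathcal E$ is within $O(h)$ of $\sigma(\varphi(x))$. The kernel $c(\sigma(b),\sigma(b'))$ is $O(h^2)$-straight on $\frac N4\mathcal E$.*

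**Proof.** Take any $x_0\in E$ with $\varphi_0\in\mathcal E$. The measure which defines $\sigma(b)$ is carried by points that are low for a supporting function at $b$. By Lemma 4.2.1, $|\varphi(\sigma(b))-b|\lesssim h$ and $\tilde u(\sigma(b))\le m(b)+O(h)$. So $\sigma(b)$ is low for $\mathcal A$.

Now (4.2.1) gives $d(x_0,\sigma(\varphi_0))\lesssim h$. Together with $L_1^2\le\ell$, it also gives the bound on the diameter. Admissibility then follows from (1.2.2).

Next we show that two low points $x,x'$ are within $O(h)$ of each other if their positions are within $O(h)$ of a point $b\in\frac N4\mathcal E$. Join both of them to $\sigma(2\varphi_0-b)$ by minimizing geodesics. By Lemma 4.2.1, the two midpoints are low and have positions within $O(h)$ of $\varphi_0$. So they are within $O(h)$ of $x_0$. By Toponogov's theorem, $d(x,x')$ is at most a constant times the distance between the midpoints. Hence $d(x,x')\lesssim h$.

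Finally let $x_t$ divide a minimizing geodesic from $\sigma(b)$ to $\sigma(b')$ in the ratio $t:(1-t)$, and put $b_t=(1-t)b+tb'$. By Lemma 4.2.1 and the previous paragraph, $d(x_t,\sigma(b_t))\lesssim h$. For the corresponding two-point measure $\lambda$ we have $Q_c(\lambda;x_t)=0$. So (1.2.1) at $x_t$ gives $Q_c(\lambda;\sigma(b_t))\lesssim h^2$. Q.E.D.

### 4.3 The descent.

**4.3.1 Proposition.** *For every $\alpha>0$ there is $C=C(n,\theta',\delta,\alpha)$ with the following property. In the situation $(*)$ there is a cell of dimension at most $k$ and of level*

$$H\le\min\big(\ell,\ Cr(\ell/r)^\alpha\big)$$

*whose body contains a subset of $E$ of density at least $C^{-1}(r/\ell)^\alpha$ times the density of $E$.*

**Proof.** We may assume that $\mu(E)>0$ and $\alpha<1/2$. If $\ell/r$ is bounded in terms of the parameters, the original cell will do. So we assume that $\ell/r$ is large, and we pass to the heaviest of the sets $E'$. If $k=0$, then by Lemma 4.2.2 with $h=r$ the set $E$ lies in a ball of radius $O(r)$, and we are done. Let $k\ge1$.

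*Step 1: iteration.* Let $\mathcal E_0$ be the $\|\cdot\|$-ball of radius $\delta^2$ about $\varphi_*$. It contains $\varphi(E)$ and is adapted to some $h_0\approx\delta^2\ell$. On $10\mathcal E_0$ the kernel $c(\sigma(b),\sigma(b'))$ is a gauge plus $O(\ell^2)$. This is because $\kappa=O(\ell^2)$ and $\varphi(\sigma(b))=b+O(h_0)$.

Put $h_l=K^{-l}h_0$. Suppose that $\mathcal E_l$ is adapted to $h_l$, and that on $10\mathcal E_l$ our kernel is within $A_l$ of a gauge. Let $\mu_l=\mu(E\cap\varphi^{-1}\mathcal E_l)$.

Identify $\mathcal E_l$ with the unit ball. Apply Proposition 3.2.1 to the kernel minus the gauge, to the function $(m-\mathcal A)/h_l$, and to the normalized image of $\mu|_E$ on $\mathcal E_l$. As long as $h_{l+1}\ge r$, this gives an ellipsoid $\mathcal E_{l+1}$ adapted to $h_{l+1}$. Then apply Lemmas 4.2.2 and 3.1.1 to the simplex which comes with it. We obtain

$$\frac{\mu_{l+1}|\mathcal E_{l+1}|}{h_{l+1}^k}\ge\frac1{C_3}\,\frac{\mu_l|\mathcal E_l|}{h_l^k},\qquad\frac{A_{l+1}}{h_{l+1}^2}\le C_3\frac{A_l}{h_l^2}+C',$$

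where $C_3\ge2$ depends only on $n$, and $C'$ depends on $K$ and $\theta'$.

Stop when $h=h_l\in[r,Kr]$, and write $\mathcal E=\mathcal E_l$. Choose $K$ so large that $C_3^l\le(\ell/r)^{\alpha'}$, where $\alpha'$ is a small multiple of $\alpha$. The original weight is $\approx h_0^k/|\mathcal E_0|$. So $\mu_l|\mathcal E|/h^k$ is at least $C^{-1}(r/\ell)^{\alpha'}$ times the density of $E$. Also $A_l\le H^2$, where $H=Cr(\ell/r)^{\alpha'}\ge h$.

*Step 2: a new cell.* Let $\mathcal E^0$ be the translate of $\mathcal E$ centered at $0$. Cover $\mathcal E$ by boundedly many translates of $\frac12c_4\mathcal E^0$, where $c_4$ is a small constant. Keep the part of $E$ over the heaviest of them. Take a point $x_0$ in this part, and put $\varphi_0=\varphi(x_0)$ and $o'=\sigma(\varphi_0)$. For $b\in\mathcal E^0$ choose $v(b)\in\log_{o'}\sigma(\varphi_0+b)$.

For every measure on $\varphi_0+\mathcal E^0$ with mean $\varphi_0$, the quantity (1.2.2) at $o'$ is $O(H^2)$. Apply this first to the vertices $b_a$ of a simplex inscribed in $\mathcal E^0$ and regular with respect to it. We get $\operatorname{def}(v(b_a),v(b_{a'}))\lesssim H^2$, and a linear map $J'$ with $v(b_a)=J'b_a+O(H)$. Apply it next to these vertices and one more point. We get $v(b)=J'b+O(H)$ for all $b\in\mathcal E^0$.

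By Lemma 1.2.2, the pair $(o',J'(c_4\mathcal E^0))$ is a cell of level $CH$ and of dimension at most $k$. By Lemma 4.2.2 and (1.2.1), its body contains the chosen part of $E$.

Since $\varphi$ is $2$-Lipschitz, $|J'b|\ge|b|/2-CH$ on $\mathcal E^0$. By the minimax characterization of semi-axes, the weight of the new cell is $\lesssim H^k/|\mathcal E|$. The proposition follows if $\alpha'$ is small enough; note that $CH\le\ell$ because $\ell/r$ is large. Q.E.D.

## 5 Proof of the main theorem.

### 5.1 Induction on the number of strainers.

**5.1.1 Proposition.** *For $k=0,\dots,n$ there are $\theta_k,h_k>0$ with the following property. Let $E$ be a subset of the body of a cell of dimension at most $k$ and of level $h\le h_k$. Assume that all points of $E$ are $(k,\theta_k)$-strained at scale $h$. Then for every $\alpha>0$ the density of $E$ is at most $C(n,\alpha)\Lambda^\alpha$.*

**Proof.** We use descending induction on $k$. For $k=n$, take $\theta_n$ and $h_n$ small. Apply Proposition 2.3.1 with $s=\theta_nh$, and then Proposition 2.4.1.

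Let $k<n$. Put $\theta'=\theta_{k+1}$ and choose $\delta$ as in Section 4. Take $\theta_k$ so small that the cells produced by Proposition 2.3.1 are $\delta$-long. Then take $h_k\le\min(\theta_k,h_{k+1})$ small enough for Lemma 1.3.1 and for Section 4. None of these choices depends on $\alpha$.

Since $\mu\le\Lambda\,\mathrm{vol}$ and $k<n$, inequality (2.1.1) shows that

$$\text{in a cell of dimension at most }k\text{ and level }H\text{ all densities are }\lesssim\Lambda H.\tag{5.1.1}$$

So we may assume that $\ell_1:=\theta_kh>1/\Lambda$. Let $r_*$ be the largest number of the form $2^{-i}\ell_1$ which does not exceed $1/\Lambda$.

To each $x\in E$ attach its stable ranges $[r_i,\ell_i]$, $i\le m$, from Lemma 1.3.1. Attach also the first index $i_0$ for which $x$ is $(k+1,\theta_{k+1})$-strained at scale $\ell_{i_0}/(10n)$; put $i_0=m+1$ if there is none. These data take at most $(C\log2\Lambda)^C$ values. Losing this factor in the density, we may assume that they are the same for all $x\in E$.

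Fix a small $\alpha'>0$. For $i=1,\dots,i_0-1$ we do two things.

1. Apply Proposition 2.3.1 with $s=\ell_i$, after raising the current level to $\ell_i/\theta_k$ if it is smaller. This puts us in the situation $(*)$ for the range $[r_i,\ell_i]$.
2. Apply Proposition 4.3.1 with the exponent $\alpha'$. This gives a cell of dimension at most $k$ and of level at most $\min(\ell_i,Cr_i\Lambda^{\alpha'})$.

Since $r_i=2\ell_{i+1}$, each of these operations decreases the density by a factor of at most $C\Lambda^{C'\alpha'}$. Here $C'$ does not depend on $\alpha'$. The number of operations is at most $2N_\delta$.

If $i_0=m+1$, the last cell has level at most $C\Lambda^{\alpha'-1}$, and (5.1.1) applies. Otherwise apply Proposition 2.3.1 once more, with $s=\ell_{i_0}/(10n)$, and use the induction hypothesis with the exponent $\alpha'$.

In both cases the density of $E$ is at most $C(\log2\Lambda)^C\Lambda^{C''\alpha'}$, where $C''$ does not depend on $\alpha'$. It remains to take $\alpha'$ small. Q.E.D.

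### 5.2 End of the proof.

**Proof of Theorem 0.2.1.** The unit ball is covered by $C(n)$ balls of radius $h_0$. Each of them is the body of a $0$-cell of weight $1$. For $k=0$ the hypothesis on strainers in Proposition 5.1.1 is empty. Hence $\mu(B(x,1))\le C(n,\alpha)\Lambda^\alpha$. Q.E.D.
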